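\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand*{\RR}{\mathbb{R}}
\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\KK}{\mathbb{K}}
\newcommand*{\ZZ}{\mathbb{Z}}
\newcommand*{\TT}{\mathbb{T}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\mm}{\mathfrak{m}}
\newcommand*{\ind}[1]{\mathbf{1}_{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The Beurling--Ahlfors transform and UMD constants]{The Beurling--Ahlfors transform\\ and UMD constants}
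\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be the Beurling--Ahlfors transform and $\beta_{p,X}$ the complex UMD constant of a Banach space $X$. We show that the best constant $\kappa$ for which $\|B\|_{L^p(X)\to L^p(X)}\leq\kappa\beta_{p,X}$ holds for all $X$ does not depend on $p$ and satisfies $40/37\leq\kappa<2$. Thus the vector-valued Iwaniec conjecture is false for every $p$, although it holds on radial functions. More generally, for every smooth homogeneous Fourier multiplier we identify the best linear bound in terms of the UMD constant as the one obtained from projections of martingale transforms. We also prove that the factor $\pi/2$ between the real and complex UMD constants is sharp.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth compactly supported function $f$ on $\CC$ the Beurling--Ahlfors transform is given by
\[
 Bf(z)\coloneqq-\frac1\pi\,\mathrm{p.v.}\int_\CC\frac{f(w)}{(z-w)^2}\,dA(w).
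\]
It is the Fourier multiplier with symbol $m_B(\xi)=\bar\xi/\xi$. Iwaniec \cite{Iw} conjectured in 1982 that for $1<p<\infty$,
\begin{equation}\label{eq:Iwaniec}
 \|B\|_{L^p\to L^p}=p^*-1,\qquad p^*\coloneqq\max\{p,p/(p-1)\}.
\end{equation}
By a theorem of Burkholder \cite{Bu}, the same number is the best constant in the $L^p$ inequality for martingale transforms. This coincidence has guided much of the work on \eqref{eq:Iwaniec}, and our subject is whether there is a general principle behind it. We first recall what is known.

On radial functions $B$ reduces to Hardy's operator $Hf(t)=\frac1t\int_0^tf(s)\,ds$ minus the identity:
\begin{equation}\label{eq:radial}
 B\bigl[f(|\cdot|^2)\bigr](z)=\frac{\bar z}{z}\,(f-Hf)(|z|^2).
\end{equation}
The norm of $H-I$ on $L^p$ was found by Ba\~nuelos and Janakiraman \cite{BJ09} for $p\leq2$ (see also \cite{BO}) and by Strzelecki \cite{St17} for $p>2$. In \cite{St20}, which was the starting point of this work, Strzelecki obtained the sharp bounds for all power weights by means of special functions of Burkholder's type.

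For general functions, Ba\~nuelos and Wang \cite{BW} wrote $B$ as a projection of a martingale transform and got the bound $4(p^*-1)$. Volberg and Nazarov \cite{VN} and Ba\~nuelos and M\'endez-Hern\'andez \cite{BM} lowered the factor to $2$. Other representations use Haar systems \cite{DV} or L\'evy processes \cite{BB,BBB}. Ba\~nuelos and Janakiraman \cite{BJ08} reached the factor $1.575$ by exploiting the Euclidean structure of the range. The conjecture \eqref{eq:Iwaniec} was recently proved by Agazzi et al.\ \cite{A+}, by an argument which does not use martingales.

This leaves open whether $B$ is really dominated by martingale transforms. The question becomes precise for functions with values in a complex Banach space $X$. Write $\|B\|_{p,X}$ for the norm of $B$ on $L^p(\CC;X)$, and $\beta^\RR_{p,X}$, $\beta^\CC_{p,X}$ for the UMD constants of $X$ with real and complex signs. Geiss, Montgomery-Smith, and Saksman \cite{GMS} proved that the real and the imaginary part of $B$ both have norm exactly $\beta^\RR_{p,X}$. Their results, with the complex version of the lower bound (see Yaroslavtsev \cite{Ya}), give
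\begin{equation}\label{eq:known}
 \beta^\CC_{p,X}\leq\|B\|_{p,X}\leq2\beta^\RR_{p,X}\leq2\beta^\CC_{p,X}.
\end{equation}
The vector-valued form of Iwaniec's conjecture (cf.\ \cite{HNVW,Ya}) is the statement that
\begin{equation}\label{eq:conj}
 \|B\|_{p,X}=\beta^\CC_{p,X}\qquad\text{for every UMD space }X.
\end{equation}
For $X=\CC$ this is \eqref{eq:Iwaniec}.

The corresponding question for the Hilbert transform was answered by Lorist and van Neerven \cite{LvN}, who showed that its norm can be as large as the square of the UMD constant, up to a constant factor, and conversely. By \eqref{eq:known}, no such gap in the order of growth can occur for $B$. To decide \eqref{eq:conj} one has to control the UMD constant of an example within a factor smaller than $2$.

In this paper we construct spaces whose UMD constants can be bounded with an asymptotically exact constant. We use them to disprove \eqref{eq:conj} for every $p$, and to determine, for every smooth homogeneous multiplier, the best linear bound valid in all UMD spaces.

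\section{Results}

Throughout, $1<p<\infty$, $q=p/(p-1)$, $\KK\in\{\RR,\CC\}$, and Banach spaces are complex and nonzero. Given a filtration $\cF_0\subset\dots\subset\cF_S$ on a probability space, put $\EE_n=\EE(\cdot\,|\cF_n)$ and $\Delta_n=\EE_n-\EE_{n-1}$. A \emph{$\KK$-transform} is an operator
\[
 M=\sum_{n=1}^S\zeta_n\Delta_n,\qquad\zeta_n\in\KK,\quad|\zeta_n|\leq1.
\]
The UMD constant $\beta^\KK_{p,X}$ is the supremum of the norms of all $\KK$-transforms on $L^p(X)$; see \cite[Section~4.2]{HNVW}. Denote by $\kappa_p^\KK$ the smallest constant $\kappa$ such that
\[
 \|B\|_{p,X}\leq\kappa\,\beta^\KK_{p,X}
\]
for all UMD spaces $X$. By \eqref{eq:known} we have $1\leq\kappa_p^\KK\leq2$, and \eqref{eq:conj} says that $\kappa^\CC_p=1$. Neither endpoint is the true value.

\begin{theorem}\label{thm:B}
The constants $\kappa^\KK=\kappa_p^\KK$ do not depend on $p$, and
\[
 \frac{40}{37}\leq\kappa^\CC<2,\qquad\frac\pi2\leq\kappa^\RR<2.
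\]
In particular, \eqref{eq:conj} fails for every $1<p<\infty$. It fails already for finite-dimensional spaces.
\end{theorem}

The reduction to Hardy's operator, which produces the extremal functions in the scalar case, cannot detect this.

\begin{proposition}\label{prop:radial}
For every UMD space $X$ the norm of $H-I$ on $L^p((0,\infty);X)$ is at most $\beta^\RR_{p,X}$. Hence the same bound holds for $B$ on radial functions.
\end{proposition}

Theorem~\ref{thm:B} comes from a general result. Let $M$ be a $\KK$-transform, $A$ an event of positive probability, and $Z$ a random vector in $\RR^d$. With $g_\xi\coloneqq\ind{A}e^{i\xi\cdot Z}$, we call
\begin{equation}\label{eq:symbol}
 \mm(\xi)\coloneqq\frac{\EE[\overline{g_\xi}\,Mg_\xi]}{\PP(A)}
 =\frac1{\PP(A)}\sum_{n=1}^S\zeta_n\EE|\Delta_ng_\xi|^2
\end{equation}
a \emph{$\KK$-martingale symbol}. It is even and $|\mm|\leq1$. Restrict these functions to $\ZZ^d\setminus\{0\}$, and let $\cM^\KK$ be the closure under pointwise convergence of their combinations $\sum c_j\mm_j$ with $c_j\in\CC$, $\sum|c_j|\leq1$. For a smooth function $m\colon\RR^d\setminus\{0\}\to\CC$, homogeneous of degree $0$, define
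\[
 [m]_\KK\coloneqq\inf\bigl\{s>0:\ m|_{\ZZ^d\setminus\{0\}}\in s\cM^\KK+\CC\bigr\}\in[0,\infty],
\]
where $\CC$ stands for the constant functions. This quantity involves neither $p$ nor any Banach space. Let $\|T_m\|_{p,X}$ be the norm of the multiplier with symbol $m$ on $L^p(\RR^d;X)$.

\begin{theorem}\label{thm:general}
Let $m\colon\RR^d\setminus\{0\}\to\CC$ be smooth and homogeneous of degree $0$.
\begin{enumerate}[a)]
\item For every $p$ and every UMD space $X$,
\[
 \|T_m\|_{p,X}\leq[m]_\KK\,\beta^\KK_{p,X}+[m]_\KK+\|m\|_\infty.
\]
\item If $0<s<[m]_\KK$, then there is a sequence of finite-dimensional spaces $X_N$ such that for every $p$,
\[
 \|T_m\|_{p,X_N}\to\infty,\qquad\liminf_{N\to\infty}\frac{\|T_m\|_{p,X_N}}{\beta^\KK_{p,X_N}}>s.
\]
\end{enumerate}
Moreover, $\kappa^\KK_p=[m_B]_\KK$.
\end{theorem}

Part a) is the classical projection method, and the new content is its converse b). A bound $\|T_m\|_{p,X}\leq s\beta^\KK_{p,X}+O(1)$, valid for one $p$ and all $X$, can always be derived from a martingale representation with the same constant $s$. Since martingale symbols are even, b) also shows that the Hilbert transform has no linear bound, as first proved, with the sharp rate, in \cite{LvN}.

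The same construction compares the two UMD constants. The upper bound in the next theorem is well known; the point is that it is sharp.

\begin{theorem}\label{thm:RC}
For every $1<p<\infty$ the supremum of $\beta^\CC_{p,X}/\beta^\RR_{p,X}$ over all UMD spaces $X$ equals $\pi/2$.
\end{theorem}

We do not know the numerical values of $\kappa^\CC$ and $\kappa^\RR$, and we have no reason to think that $40/37$ is optimal. Our proof that they are smaller than $2$ is perturbative and yields only a small gain.

In Section~\ref{sec:prelim} we prove Theorem~\ref{thm:general}~a) and Proposition~\ref{prop:radial}, and state the main technical result, Proposition~\ref{prop:main}. Its proof occupies Section~\ref{sec:trees}. Theorems~\ref{thm:general}, \ref{thm:B}, and \ref{thm:RC} are completed in Sections~\ref{sec:general}, \ref{sec:B}, and \ref{sec:RC}, respectively.

\section{Preliminaries}\label{sec:prelim}

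Besides Doob's inequalities we use three standard facts.
\begin{enumerate}[(F1)]
\item In the definition of $\beta^\KK_{p,X}$ it suffices to take \emph{dyadic} transforms, that is, those on $\{-1,1\}^S$ with the uniform measure and with $\cF_n$ generated by the first $n$ coordinates (Maurey; see \cite[Theorem~4.2.5]{HNVW}).
\item If $X$ is a Hilbert space, then $\beta^\CC_{p,X}=p^*-1$ \cite{Bu}.
\item Let $\TT^d=\RR^d/2\pi\ZZ^d$ with normalized measure, $e_\xi(t)=e^{i\xi\cdot t}$, and let $m(0)$ be the mean of $m$ over the unit sphere. Then $\|T_m\|_{p,X}$ equals the norm on $L^p(\TT^d;X)$ of the operator $\sum x_\xi e_\xi\mapsto\sum m(\xi)x_\xi e_\xi$, and also the norm of its restriction to functions of mean zero. This is de Leeuw's transference; see \cite[Lemma~2.2]{GMS}, whose proof is the same for complex scalars. We denote the periodic operator by $T_m$ too.
\end{enumerate}

\subsection{Upper bounds for best constants}

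The following is the argument of \cite{BW,BM,BB} in an abstract form.

\begin{lemma}\label{lem:proj}
If $\mm\in\cM^\KK$ and $f$ is an $X$-valued trigonometric polynomial of mean zero, then $\|T_\mm f\|_{L^p(\TT^d;X)}\leq\beta^\KK_{p,X}\|f\|_{L^p(\TT^d;X)}$.
\end{lemma}

\begin{proof}
The inequality is preserved by absolutely convex combinations and pointwise limits, so let $\mm$ be given by \eqref{eq:symbol}. For $f=\sum x_\xi e_\xi$ consider the random polynomial
\[
 G(t)=M\bigl[\ind{A}f(t+Z)\bigr]=\sum x_\xi e_\xi(t)Mg_\xi.
\]
Then $T_\mm f(t)=\EE[\ind{A}G(t-Z)]/\PP(A)$. By Jensen's inequality and translation invariance,
\[
 \int\|T_\mm f\|^p\leq\frac1{\PP(A)}\int\EE\|G(t)\|^p\,dt
 \leq\frac{(\beta^\KK_{p,X})^p}{\PP(A)}\int\EE\bigl[\ind{A}\|f(t+Z)\|^p\bigr]dt,
\]
and the last integral equals $\PP(A)\int\|f\|^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}~a)]
If $m=s\mm+c$ on $\ZZ^d\setminus\{0\}$ with $\mm\in\cM^\KK$, then $|c|\leq s+\|m\|_\infty$. By (F3) and Lemma~\ref{lem:proj}, $\|T_m\|_{p,X}\leq s\beta^\KK_{p,X}+|c|$. Take the infimum over $s$.
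\end{proof}

\subsection{Method of the proof}

If $m$ has no martingale representation with a given constant, the Hahn--Banach theorem supplies a linear inequality which holds for martingale symbols and fails for $m$. We shall turn any such inequality into a Banach space.

Let $\Sigma$ be a finite set, $\chi_1,\dots,\chi_r$ unimodular functions on $\Sigma$, and $a_1,\dots,a_r$ complex numbers with
\begin{equation}\label{eq:a}
 \sum_ka_k=0,\qquad\sum_k|a_k|=1.
\end{equation}
Suppose that $\gamma>0$ is such that
\begin{equation}\label{eq:hyp}
 \Bigl|\sum_{n}\zeta_n\sum_ka_k\,\EE\bigl|\Delta_n\bigl(\ind{A}\chi_k(Y)\bigr)\bigr|^2\Bigr|\leq\gamma\,\PP(A)
\end{equation}
for every $\KK$-transform $\sum\zeta_n\Delta_n$, every event $A$, and every $\Sigma$-valued random variable $Y$.

We repeat this configuration at every vertex of a tree of depth $N$. For words $v,z$ over $\Sigma$ write $z\succeq v$ if $z$ begins with $v$. Let $E_N=\CC^{\Sigma^N}$, with unit vectors $\delta_z$ and the usual norms $\|\cdot\|_1$, $\|\cdot\|_2$. For $x\in E_N$ put
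\[
 x(v)\coloneqq\sum_{z\in\Sigma^N,\ z\succeq v}x(z),\qquad J_{v,k}x\coloneqq\sum_{c\in\Sigma}\chi_k(c)\,x(vc),
\]
and define sesquilinear forms
\begin{equation}\label{eq:K}
 K_j(x,y)\coloneqq\sum_{v\in\Sigma^{j-1}}\sum_ka_k\,J_{v,k}x\,\overline{J_{v,k}y},\qquad K\coloneqq\sum_{j=1}^NK_j.
\end{equation}
From now on $N$ runs through the perfect squares.

\begin{proposition}\label{prop:main}
Assume \eqref{eq:a} and \eqref{eq:hyp}. There are normed spaces $X_N=(E_N,\|\cdot\|_{X_N})$ such that
\begin{equation}\label{eq:sandwich}
 \|x\|_{X_N}\leq\|x\|_1,\qquad|K(x,y)|\leq\|x\|_{X_N}\|y\|_1
\end{equation}
for all $x,y\in E_N$, and for every $1<p<\infty$,
\[
 \limsup_{N\to\infty}\frac{\beta^\KK_{p,X_N}}{N}\leq\gamma.
\]
\end{proposition}

The hypothesis \eqref{eq:hyp} controls $\EE K(M\mu,\nu)$ when $\mu=\nu$ is a random probability vector. To bound a UMD constant we need unrelated complex vectors $\mu$ and $\nu$ of random size. We shall write both as densities with respect to a single random probability vector. Conditioning on more and more letters, at suitable stopping times, turns these densities into martingales indexed by the depth in the tree. Their quadratic variation does not grow with $N$, so on most levels they act as constants and \eqref{eq:hyp} applies.

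The passage from this estimate to a space uses an auxiliary Euclidean norm built from block sums. A norm of this kind also appears in the examples of \cite{LvN}.

\subsection{Warm-up: radial functions}

Here an explicit martingale is available; compare \cite{BO,St17}.

\begin{proof}[Proof of Proposition~\ref{prop:radial}]
By density we may take $f\in C_c^1((0,\infty);X)$. Fix $R>0$ and give $(0,R]$ the normalized Lebesgue measure. Let $t_n=R(1-n/S)$, and let $\cF_n$ be generated by the intervals $(t_j,t_{j-1}]$, $1\leq j\leq n$. For $t\in(t_n,t_{n-1}]$,
\[
 \Delta_jf(t)=\begin{cases}
 Hf(t_j)-Hf(t_{j-1})&\text{if }j<n,\\
 f(t)-Hf(t)+O(1/S)&\text{if }j=n,\\
 0&\text{if }j>n.
 \end{cases}
\]
Take $\zeta_j=(-1)^j$. Since $Hf\in C^2([0,R];X)$, two consecutive terms with $j<n$ cancel up to $O(1/S^2)$. Hence $\|Mf(t)\|=\|f(t)-Hf(t)\|+O(1/S)$ uniformly in $t$. Let $S\to\infty$ and then $R\to\infty$. The second assertion follows from \eqref{eq:radial}.
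\end{proof}

\subsection{Auxiliary lemmas}

Define Hilbertian seminorms on $E_N$ by
\[
 |x|_j^2\coloneqq\sum_{v\in\Sigma^{j-1}}\sum_k|a_k|\,|J_{v,k}x|^2.
\]

\begin{lemma}\label{lem:basic}
We have $|K_j(x,y)|\leq|x|_j|y|_j$ and $|x|_j\leq\|x\|_1$. Moreover, if $I\subset\{1,\dots,l\}$, $l\leq N$, then
\begin{equation}\label{eq:cancel}
 \Bigl|\sum_{j\in I}K_j(x,y)\Bigr|\leq\sum_{w\in\Sigma^l}|x(w)|\cdot\sum_{w\in\Sigma^l}|y(w)|\leq\|x\|_1\|y\|_1.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality, and the second follows from $|J_{v,k}x|\leq\sum_{z\succeq v}|x(z)|$. Next, $K_j(\delta_z,\delta_{z'})$ equals $\sum_ka_k\chi_k(z_j)\overline{\chi_k(z'_j)}$ if $z$ and $z'$ agree before position $j$, and vanishes otherwise. By \eqref{eq:a}, it can be nonzero only if $j$ is the first position where $z$ and $z'$ differ. So $\sum_{j\in I}K_j(\delta_z,\delta_{z'})$ has modulus at most $1$, and it depends only on the first $l$ letters of $z$ and $z'$. This gives \eqref{eq:cancel}.
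\end{proof}

The next lemma is a version of Bourgain's device of rapidly increasing frequencies \cite{Bo}; see also \cite{GMS}.

\begin{lemma}\label{lem:freq}
Let $u,v\in L^4(\TT^d)$, $\int v=0$, and $g_n(t)=u(t)v(nt)$. Then, with the inner product of $L^2(\TT^d)$,
\[
 \lim_{n\to\infty}\langle T_mg_n,g_n\rangle=\|u\|_2^2\,\langle T_mv,v\rangle.
\]
\end{lemma}

\begin{proof}
Since $\|g_n\|_2\leq\|u\|_4\|v\|_4$, we may assume that $u$ and $v$ are trigonometric polynomials. For large $n$ the left-hand inner product is then $\sum_{\eta,\xi}m(\eta+n\xi)|\hat u(\eta)|^2|\hat v(\xi)|^2$, and $m(\eta+n\xi)\to m(\xi)$ for $\xi\neq0$.
\end{proof}

\section{Estimates for martingale transforms on trees}\label{sec:trees}

In this section we assume \eqref{eq:a} and \eqref{eq:hyp}. Let $M=\sum\zeta_n\Delta_n$ be a dyadic $\KK$-transform on $\Omega=\{-1,1\}^S$, and let $\mu,\nu\colon\Omega\to E_N$. We write $\mu_n=\EE_n\mu$, and similarly for other functions on $\Omega$ and for stopping times. Note that a nonnegative dyadic martingale can at most double in one step, and that
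\begin{equation}\label{eq:orth}
 \EE K(M\mu,\nu)=\sum_n\zeta_n\,\EE K(\Delta_n\mu,\Delta_n\nu)=\EE K(\mu,M^*\nu).
\end{equation}
The same identity holds for any sesquilinear form in place of $K$.

We start with an estimate whose error term involves supremum norms.

\begin{lemma}\label{lem:bounded}
We have
\[
 |\EE K(M\mu,\nu)|\leq\gamma N\,\EE\Bigl[\frac{\|\mu\|_1^p}p+\frac{\|\nu\|_1^q}q\Bigr]+6pq\,N^{3/4}\max_\Omega\|\mu\|_1\max_\Omega\|\nu\|_1.
\]
\end{lemma}

\begin{proof}
Put $N=L^2$ and $D=pq\max\|\mu\|_1\max\|\nu\|_1$. Choose random probability vectors $\rho,\rho'$ on $\Sigma^N$ with $|\mu(z)|=\|\mu\|_1\rho(z)$ and $|\nu(z)|=\|\nu\|_1\rho'(z)$, and let
\[
 \lambda\coloneqq\rho/q+\rho'/p.
\]
Enlarge $\Omega$ to $\Omega\times\Sigma^N$, so that the second coordinate $Z$ has conditional law $\lambda$ given the first. The $\sigma$-algebras $\cF_n$ still refer to the first coordinate only. For a scalar random variable $f$ on the enlarged space define $\Lambda f\colon\Omega\to E_N$ by $(\Lambda f)(z)=f(\cdot,z)\lambda(z)$. Then
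\[
 (\Lambda f)(u)=\EE_S\bigl[f\ind{\{Z\succeq u\}}\bigr]\quad\text{for every word }u,\qquad\|\Lambda f\|_1\leq\EE_S|f|.
\]
The variables $\varphi=\mu(Z)/\lambda(Z)$ and $\psi=\nu(Z)/\lambda(Z)$ satisfy
\[
 \Lambda\varphi=\mu,\qquad\Lambda\psi=\nu,\qquad\|\varphi\|_\infty\|\psi\|_\infty\leq D.
\]

For a word $u$ let $\tau_u$ be the first $n$ with $\lambda_n(u)>1/L$, and $\tau_u=S$ if there is none. If $w\succeq u$, then $\tau_w\geq\tau_u$. Hence the $\sigma$-algebras
\[
 \mathcal G_l\coloneqq\sigma\bigl(C\cap\{Z\succeq u\}:\ u\in\Sigma^l,\ C\in\cF_{\tau_u}\bigr),\qquad0\leq l\leq N,
\]
increase with $l$. Put $\varphi^b=\EE(\varphi\,|\,\mathcal G_{bL})$ and $\psi^b=\EE(\psi\,|\,\mathcal G_{bL})$ for $0\leq b\leq L$. We divide the levels into blocks $I_b=\{(b-1)L+1,\dots,bL\}$, $1\leq b\leq L$, and set
\[
 \Gamma_b(f,g)\coloneqq\sum_{j\in I_b}\EE K_j(M\Lambda f,\Lambda g).
\]
Thus $\EE K(M\mu,\nu)=\sum_b\Gamma_b(\varphi,\psi)$.

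\emph{Step 1: replacing $\varphi,\psi$ by $\varphi^b,\psi^b$.}
For $w\in\Sigma^{bL}$ let $h_w=(\Lambda(\varphi-\varphi^b))(w)$. By the definition of $\mathcal G_{bL}$ we have $\EE(h_w\,|\,\cF_{\tau_w})=0$. So $\Delta_nh_w=0$ on $\{n\leq\tau_w\}$, and $Mh_w$ vanishes on $\{\tau_w=S\}$. The maximal inequality gives $\PP(\tau_w<S)\leq L\lambda_0(w)$. Since $M$ is a contraction on $L^2$,
\begin{align*}
 \sum_w\EE|Mh_w|&\leq\Bigl(\sum_w\PP(\tau_w<S)\Bigr)^{1/2}\Bigl(\sum_w\EE|h_w|^2\Bigr)^{1/2}\\
 &\leq\sqrt L\,\|\varphi-\varphi^b\|_{L^2}\leq\sqrt L\,\|\varphi\|_\infty.
\end{align*}
By \eqref{eq:cancel}, $|\Gamma_b(\varphi-\varphi^b,\psi)|\leq D\sqrt L$. Moving $M$ to the second argument as in \eqref{eq:orth}, we get the same bound for $\Gamma_b(\varphi^b,\psi-\psi^b)$. Therefore
\begin{equation}\label{eq:step1}
 \sum_b\bigl|\Gamma_b(\varphi,\psi)-\Gamma_b(\varphi^b,\psi^b)\bigr|\leq2DL^{3/2}.
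\end{equation}

\emph{Step 2: replacing $\varphi^b,\psi^b$ by $\varphi^{b-1},\psi^{b-1}$.}
The first part of Lemma~\ref{lem:basic} and the contractivity of $M$ on Hilbert space valued $L^2$ give $|\Gamma_b(f,g)|\leq L\|f\|_{L^2}\|g\|_{L^2}$. The differences $\varphi^b-\varphi^{b-1}$ are orthogonal, so $\sum_b\|\varphi^b-\varphi^{b-1}\|_{L^2}\leq\sqrt L\,\|\varphi\|_\infty$, and likewise for $\psi$. Hence
\begin{equation}\label{eq:step2}
 \sum_b\bigl|\Gamma_b(\varphi^b,\psi^b)-\Gamma_b(\varphi^{b-1},\psi^{b-1})\bigr|\leq2DL^{3/2}.
\end{equation}

\emph{Step 3: the main term.}
Fix $b$, and let $u$ run over $\Sigma^{(b-1)L}$. On $\{Z\succeq u\}$ the variables $\varphi^{b-1}$ and $\psi^{b-1}$ are equal to
\[
 F_u\coloneqq\frac{\mu_{\tau_u}(u)}{\lambda_{\tau_u}(u)},\qquad G_u\coloneqq\frac{\nu_{\tau_u}(u)}{\lambda_{\tau_u}(u)}\qquad(0/0\coloneqq0).
\]
These are $\cF_{\tau_u}$-measurable and bounded by $\|\varphi\|_\infty$ and $\|\psi\|_\infty$. Let $\lambda^u$ be the vector which agrees with $\lambda$ on $\{z:z\succeq u\}$ and vanishes elsewhere. For $j\in I_b$ the form $K_j$ does not couple different words $u$, so
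\begin{equation}\label{eq:split}
 \Gamma_b(\varphi^{b-1},\psi^{b-1})=\sum_{j\in I_b}\sum_u\EE\sum_n\zeta_nK_j\bigl(\Delta_n(F_u\lambda^u),\Delta_n(G_u\lambda^u)\bigr).
\end{equation}
Fix $j$ and $u$, write $\tau=\tau_u$, and split the inner sum at $\tau$.

Consider first $n\leq\tau$. Either $\tau\equiv0$ and there are no such terms, or $\tau\geq1$ everywhere, and then $\lambda_\tau(u)\leq2/L$. In the latter case
\[
 \EE\sum_{n\leq\tau}|\Delta_n(F_u\lambda^u)|_j^2\leq\EE|F_u\lambda^u_\tau|_j^2\leq\|\varphi\|_\infty^2\,\EE\bigl[\lambda_\tau(u)^2\bigr]\leq\frac2L\|\varphi\|_\infty^2\lambda_0(u),
\]
and similarly for $G_u$. So these terms contribute at most $2D\lambda_0(u)/L$.

For $n>\tau$ the summand is $F_u\overline{G_u}\,\zeta_nK_j(\Delta_n\lambda^u,\Delta_n\lambda^u)$. Condition on an atom of $\cF_\tau$; there $\tau$, $F_u$, and $G_u$ are constant. For $v\in\Sigma^{j-1}$ with $v\succeq u$ we have
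\[
 J_{v,k}\lambda_n^u=\EE_n\bigl[\ind{\{Z\succeq v\}}\chi_k(Z_j)\bigr].
\]
Apply \eqref{eq:hyp}, under the conditional measure, to $\sum_{n>\tau}\zeta_n\Delta_n$, $A=\{Z\succeq v\}$, and $Y=Z_j$. Summing over $v$, we see that the terms with $n>\tau$ contribute at most $\gamma\,\EE[|F_uG_u|\lambda_\tau(u)]$. By the conditional H\"older inequality,
\begin{align*}
 |\mu_\tau(u)|&\leq\bigl(\EE_\tau[\|\mu\|_1^p\rho(u)]\bigr)^{1/p}\rho_\tau(u)^{1/q},\\
 |\nu_\tau(u)|&\leq\bigl(\EE_\tau[\|\nu\|_1^q\rho'(u)]\bigr)^{1/q}\rho'_\tau(u)^{1/p}.
\end{align*}
The weights in the definition of $\lambda$ ensure that $\rho_\tau(u)^{1/q}\rho'_\tau(u)^{1/p}\leq\lambda_\tau(u)$. Thus, by Young's inequality,
\[
 \EE\bigl[|F_uG_u|\lambda_\tau(u)\bigr]\leq\EE\Bigl[\frac{\|\mu\|_1^p}p\rho(u)+\frac{\|\nu\|_1^q}q\rho'(u)\Bigr].
\]
We now sum over $u$ and $j$ in \eqref{eq:split} and obtain
\[
 |\Gamma_b(\varphi^{b-1},\psi^{b-1})|\leq\gamma L\,\EE\Bigl[\frac{\|\mu\|_1^p}p+\frac{\|\nu\|_1^q}q\Bigr]+2D.
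\]
Summing over $b$ and adding \eqref{eq:step1} and \eqref{eq:step2} finishes the proof.
\end{proof}

Next we remove the supremum norms. Let $\Theta_N$ be the supremum of $|\EE K(M\mu,\nu)|$ over all dyadic $\KK$-transforms $M$ and all $\mu,\nu$ with $\EE\|\mu\|_1^p\leq1$ and $\EE\|\nu\|_1^q\leq1$.

\begin{lemma}\label{lem:Theta}
We have $\limsup_{N\to\infty}\Theta_N/N\leq\gamma$.
\end{lemma}

\begin{proof}
Take such $M,\mu,\nu$ and put
\[
 W_n\coloneqq\frac1p\bigl(\EE_n\|\mu\|_1\bigr)^p+\frac1q\bigl(\EE_n\|\nu\|_1\bigr)^q,\qquad Q\coloneqq2^{p^*}.
\]
Then $W_0\leq1$, $\EE W_S\leq1$, and $W_n\leq QW_{n-1}$. By Doob's inequality, $\EE\max_nW_n\leq C$, where $C$ depends only on $p$. For $k\geq0$ let $\sigma_k$ be the first $n$ with $W_n>Q^k$, and $\sigma_k=\infty$ if there is none. Then
\[
 W_{\sigma_k\wedge S}\leq Q^{k+1},\qquad\sum_{k\geq0}Q^k\,\PP(\sigma_k<\infty)\leq2C.
\]
Fix an integer $R\geq1$. One of the residue classes modulo $R$ contributes at most $2C/R$ to the last sum. Let $k_1<k_2<\dots$ be its nonnegative elements, and put $t_0=0$ and $t_l=\sigma_{k_l}$ for $l\geq1$.

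Split the sum in \eqref{eq:orth} into the ranges $t_l<n\leq t_{l+1}\wedge S$, $l\geq0$. Each atom of $\cF_{t_l}$ contained in $\{t_l<\infty\}$ is a subcube of $\Omega$. On it we apply Lemma~\ref{lem:bounded} to $\sum_{n>t_l}\zeta_n\Delta_n$ and to the functions $\mu_t,\nu_t$, where $t=t_{l+1}\wedge S$. They satisfy
\[
 \frac{\|\mu_t\|_1^p}p+\frac{\|\nu_t\|_1^q}q\leq W_t\leq Q^{k_{l+1}+1},
\]
so $\max\|\mu_t\|_1\max\|\nu_t\|_1\leq2Q^{k_{l+1}+1}$, because $p^{1/p}q^{1/q}\leq2$. For the main terms we use
\[
 \sum_{l\geq0}\EE\bigl[\ind{\{t_l<\infty\}}W_{t_{l+1}\wedge S}\bigr]=\EE W_S+\sum_{l\geq1}\EE\bigl[\ind{\{t_l<\infty\}}W_{t_l}\bigr]\leq1+\frac{2CQ}R,
\]
and for the error terms
\[
 \sum_{l\geq0}Q^{k_{l+1}+1}\,\PP(t_l<\infty)\leq Q^{R+1}(1+2C).
\]
Consequently,
\[
 \frac{\Theta_N}N\leq\gamma\Bigl(1+\frac{2CQ}R\Bigr)+12pq\,Q^{R+1}(1+2C)N^{-1/4}.
\]
Let $N\to\infty$ and then $R\to\infty$.
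\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For $x\in E_N$ define
\begin{gather*}
 \|x\|_*\coloneqq\sup_{\|y\|_1\leq1}|K(x,y)|,\qquad|x|^2\coloneqq\|x\|_2^2+\sum_{j=1}^N|x|_j^2,\qquad\|x\|_\circ\coloneqq\|x\|_*+|x|,\\
 \|x\|_{X_N}\coloneqq\min\bigl\{\|x'\|_1+\|x''\|_\circ:\ x=x'+x''\bigr\}.
\end{gather*}
The last expression is a norm which does not depend on $p$. By \eqref{eq:cancel} we have $\|x\|_*\leq\|x\|_1$. Hence $\|x\|_*\leq\|x\|_{X_N}\leq\|x\|_1$, which is \eqref{eq:sandwich}. Lemma~\ref{lem:basic} also gives $\|x\|_*\leq\sqrt N|x|$ and $|x|^2\leq(N+1)\|x\|_1^2$. Thus
\[
 |x|\leq\|x\|_\circ\leq2\sqrt N|x|,\qquad|x|\leq2\sqrt N\|x\|_1.
\]

Let $M$ be a dyadic $\KK$-transform and $\|f\|_{L^p(X_N)}\leq1$. Decompose $f=f'+f''$ optimally at every point, so that $\EE\|f'\|_1^p\leq1$ and $\EE\|f''\|_\circ^p\leq1$. By duality, $(\EE\|Mf'\|_*^p)^{1/p}\leq\Theta_N$. Applying (F2) to the Euclidean norm $|\cdot|$, we get
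\[
 \bigl(\EE|Mf'|^p\bigr)^{1/p}\leq2(p^*-1)\sqrt N,\qquad\bigl(\EE\|Mf''\|_\circ^p\bigr)^{1/p}\leq2(p^*-1)\sqrt N.
\]
Since $\|\cdot\|_{X_N}\leq\|\cdot\|_\circ$, it follows from (F1) that
\[
 \beta^\KK_{p,X_N}\leq\Theta_N+4(p^*-1)\sqrt N.
\]
It remains to use Lemma~\ref{lem:Theta}.
\end{proof}

\section{Estimates for general multipliers}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}~b)]
Give the space of functions on $\ZZ^d\setminus\{0\}$ the product topology. The set $\cM^\KK$ is compact, so $s\cM^\KK+\CC$ is closed. It is absolutely convex and does not contain $m$. By the Hahn--Banach theorem there are $\xi_1,\dots,\xi_r\in\ZZ^d\setminus\{0\}$ and $a_1,\dots,a_r\in\CC$ with
\[
 \Bigl|\sum_ka_km(\xi_k)\Bigr|>\sup\Bigl\{\Bigl|\sum_ka_k\bigl(s\mm(\xi_k)+c\bigr)\Bigr|:\ \mm\in\cM^\KK,\ c\in\CC\Bigr\}.
\]
This forces $\sum a_k=0$, and after normalization \eqref{eq:a} holds. Choose $\gamma>0$ with
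\[
 \sup_{\mm\in\cM^\KK}\Bigl|\sum_ka_k\mm(\xi_k)\Bigr|\leq\gamma<\frac1s\Bigl|\sum_ka_km(\xi_k)\Bigr|.
\]

For a large integer $h$ let $\Sigma\subset\TT^d$ be the grid of mesh $2\pi/h$, and let $\chi_k$ be the restriction of $e_{\xi_k}$ to $\Sigma$. By the choice of $\gamma$, the hypothesis \eqref{eq:hyp} is satisfied. Let $\lfloor t\rfloor\in\Sigma$ be obtained from $t\in\TT^d$ by rounding all coordinates down. The functions $\tilde\chi_k(t)=\chi_k(\lfloor t\rfloor)$ have mean zero if $h>|\xi_k|$, and they converge uniformly to $e_{\xi_k}$ as $h\to\infty$. So we may fix $h>\max_k|\xi_k|$ such that
\[
 \alpha\coloneqq\sum_ka_k\langle T_m\tilde\chi_k,\tilde\chi_k\rangle\quad\text{satisfies}\quad|\alpha|>s\gamma.
\]

Let $X_N$ be the spaces from Proposition~\ref{prop:main}. For positive integers $n_1,\dots,n_N$ define $f\colon\TT^d\to X_N$ by
\[
 f(t)\coloneqq\delta_{z(t)},\qquad z(t)\coloneqq\bigl(\lfloor n_1t\rfloor,\dots,\lfloor n_Nt\rfloor\bigr).
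\]
For $v\in\Sigma^{j-1}$ we have $J_{v,k}f(t)=\ind{\{z(t)\succeq v\}}\tilde\chi_k(n_jt)$. The sets $\{t:z(t)\succeq v\}$ depend only on $n_1,\dots,n_{j-1}$ and form a partition of $\TT^d$. By Lemma~\ref{lem:freq},
\[
 \int_{\TT^d}K_j(T_mf,f)=\sum_{v\in\Sigma^{j-1}}\sum_ka_k\langle T_mJ_{v,k}f,J_{v,k}f\rangle\longrightarrow\alpha\qquad\text{as }n_j\to\infty.
\]
This integral does not depend on $n_{j+1},\dots,n_N$. We can therefore choose the $n_j$ one after another so that each of the $N$ integrals is within $1/N$ of $\alpha$. Since $\|f(t)\|_{X_N}\leq\|f(t)\|_1=1$, (F3) and \eqref{eq:sandwich} give
\[
 \|T_m\|_{p,X_N}\geq\int_{\TT^d}\|T_mf\|_{X_N}\geq\Bigl|\int_{\TT^d}K(T_mf,f)\Bigr|\geq N|\alpha|-1.
\]
By Proposition~\ref{prop:main}, the lower limit of $\|T_m\|_{p,X_N}/\beta^\KK_{p,X_N}$ is at least $|\alpha|/\gamma>s$.
\end{proof}

\begin{proof}[Proof of the equality $\kappa^\KK_p={[m_B]_\KK}$]
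Part b) gives $\kappa_p^\KK\geq[m_B]_\KK$. Conversely, let $m_B=s\mm+c$ on $\ZZ^2\setminus\{0\}$ with $\mm\in\cM^\KK$. Since $m_B(i\xi)=-m_B(\xi)$, we have $m_B(\xi)=s(\mm(\xi)-\mm(i\xi))/2$. The set $\cM^\KK$ is invariant under the rotation $\xi\mapsto i\xi$, so $m_B\in s\cM^\KK$. Lemma~\ref{lem:proj} and (F3) yield $\kappa_p^\KK\leq s$.
\end{proof}

\section{Estimates for the Beurling--Ahlfors transform}\label{sec:B}

It remains to estimate $[m_B]_\KK$. For the lower bound we use three frequencies with sum zero and a cubic function, as in \v Sver\'ak's example of a rank-one convex function which is not quasiconvex \cite{Sv}. Let $\omega=e^{2\pi i/3}$ and
\[
 V(z)\coloneqq\frac{43}{40}\bigl(|z_1|^2+|z_2|^2+|z_3|^2\bigr)-\frac9{20}\re(z_1z_2z_3),\qquad z\in\CC^3.
\]

\begin{lemma}\label{lem:V}
If $z$ and $z+h$ lie in the closed unit polydisc of $\CC^3$, then
\[
 V(z+h)-V(z)-DV(z)h\geq\Bigl|\sum_{k=1}^3\omega^{-k}|h_k|^2\Bigr|.
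\]
In particular, $V$ is convex and nonnegative on the polydisc.
\end{lemma}

\begin{proof}
Put $x_k=|h_k|$. For $0\leq t\leq1$,
\[
 \frac12\frac{d^2}{dt^2}V(z+th)\geq\frac{43}{40}\sum_kx_k^2-\frac9{20}\sum_{k<l}x_kx_l=\frac{13}{10}\sum_kx_k^2-\frac9{40}\Bigl(\sum_kx_k\Bigr)^2.
\]
For some $\theta$ we have $|\sum\omega^{-k}x_k^2|=\sum c_kx_k^2$, where $c_k=\cos(\theta+2\pi k/3)$. By Taylor's formula it suffices to show that $(\sum x_k)^2\leq\frac{40}9\sum(y-c_k)x_k^2$ for $y=13/10$. We have the polynomial identity $4\prod_k(y-c_k)=4y^3-3y-\cos3\theta$. Its logarithmic derivative at $y=13/10$ gives
\[
 \sum_k\frac1{y-c_k}=\frac{12y^2-3}{4y^3-3y-\cos3\theta}\leq\frac{17.28}{3.888}=\frac{40}9,
\]
and the Cauchy--Schwarz inequality finishes the proof. Nonnegativity follows by taking $z=0$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:B}]
Let $\xi_1+\xi_2+\xi_3=0$ in $\ZZ^2$, with all $\xi_k\neq0$, and let $\mm$ be a $\CC$-martingale symbol as in \eqref{eq:symbol}. The vector $g=(g_{\xi_1},g_{\xi_2},g_{\xi_3})$ lies in the polydisc, and the product of its coordinates is $\ind{A}$. Hence $V(g)=\frac{111}{40}\ind{A}$. By Lemma~\ref{lem:V} and Jensen's inequality,
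\[
 \sum_n\EE\Bigl|\sum_k\omega^{-k}|\Delta_ng_{\xi_k}|^2\Bigr|\leq\EE V(\EE_Sg)-\EE V(\EE_0g)\leq\frac{111}{40}\PP(A).
\]
Therefore $|\frac13\sum_k\omega^{-k}\mm(\xi_k)|\leq\frac{37}{40}$, and this extends to all $\mm\in\cM^\CC$. Constants do not affect the sum, so
\[
 \Bigl|\frac13\sum_k\omega^{-k}m_B(\xi_k)\Bigr|\leq\frac{37}{40}[m_B]_\CC.
\]
We may choose the triples so that $\xi_k/|\xi_k|\to\omega^k$. As $m_B(\omega^k)=\omega^k$, the left-hand side tends to $1$. Thus $[m_B]_\CC\geq40/37$.

For the real case let $r\geq2$ and $a_k=e^{-2\pi ik/r}/r$, $1\leq k\leq r$. For all $x_1,\dots,x_r\in[-1,1]$,
\begin{equation}\label{eq:gammar}
 \Bigl|\sum_ka_kx_k\Bigr|\leq\gamma_r\coloneqq\max_\theta\frac1r\sum_{k=1}^r\Bigl|\cos\Bigl(\theta+\frac{2\pi k}r\Bigr)\Bigr|,\qquad\lim_{r\to\infty}\gamma_r=\frac2\pi.
\end{equation}
Since $\RR$-martingale symbols take values in $[-1,1]$, we get $|\sum a_km_B(\xi_k)|\leq\gamma_r[m_B]_\RR$ for all nonzero $\xi_1,\dots,\xi_r\in\ZZ^2$. Letting $m_B(\xi_k)\to e^{2\pi ik/r}$ and then $r\to\infty$ gives $[m_B]_\RR\geq\pi/2$.
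\end{proof}

We turn to the upper bound. The factor $2$ in \eqref{eq:known} corresponds to a Gaussian vector $Z$ in \eqref{eq:symbol}. It turns out that steps with a negative fourth cumulant do slightly better.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:B}]
Since $[m_B]_\CC\leq[m_B]_\RR$, it suffices to find $c$ with $|c|>1/2$ and $c\,m_B\in\cM^\RR$. Let $Y_l$, $l\in\ZZ$, be independent copies of the sum of a standard Gaussian variable and an independent symmetric sign. Then
\[
 \phi(t)\coloneqq|\EE e^{itY_l}|^2=e^{-t^2}\cos^2t.
\]
For small $\varepsilon>0$ and $\xi\in\CC=\RR^2$ put
\[
 w\coloneqq ie^{-\varepsilon/2},\qquad\Phi(\xi)\coloneqq\prod_{l\geq0}\phi\bigl(\sqrt\varepsilon\re(w^l\xi)\bigr),\qquad\Psi(\xi)\coloneqq\Phi(w\xi)-\Phi(\xi).
\]
Given $z\in\CC$ and $n\geq1$, let $Z=\sqrt\varepsilon\,\bar z\sum_{l\geq-n}Y_l\bar w^l$. The conditional expectation of $e^{i\xi\cdot Z}$ given $Y_{-n},\dots,Y_j$ has squared $L^2$ norm $\Phi(w^{j+1}z\xi)$. Hence
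\[
 \xi\mapsto\sum_{|j|\leq n}(-1)^j\Psi(w^jz\xi)
\]
is an $\RR$-martingale symbol. Multiply it by $z/\bar z$ and average over the annulus $e^{-\varepsilon/2}<|z|\leq1$ with respect to the probability measure $dA(z)/(\pi\varepsilon|z|^2)$. We have $(-1)^j=w^j/\bar w^j$, and the images of the annulus under multiplication by $w^j$ tile $\CC\setminus\{0\}$. Letting $n\to\infty$, we conclude that $\cM^\RR$ contains the function
\[
 \frac1{\pi\varepsilon}\int_\CC\frac z{\bar z}\,\Psi(z\xi)\frac{dA(z)}{|z|^2}=c_\varepsilon m_B(\xi),\qquad c_\varepsilon\coloneqq\frac1{\pi\varepsilon}\int_\CC\frac z{\bar z}\,\Psi(z)\frac{dA(z)}{|z|^2}.
\]
The integrals converge absolutely. Indeed, for $z=x+iy$ we have $\Psi(z)=\Phi(wz)(1-\phi(\sqrt\varepsilon x))$, and the bounds $1-2t^2\leq\phi(t)\leq e^{-t^2}$ give, for small $\varepsilon$,
\begin{equation}\label{eq:tail}
 0\leq\Psi(z)\leq2\varepsilon|z|^2e^{-|z|^2/4}.
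\end{equation}

We now expand $c_\varepsilon$. Near zero, $-\log\phi(t)=2t^2+t^4/6+O(t^6)$. The number $|\re(w^lz)|$ equals $e^{-l\varepsilon/2}|x|$ for even $l$ and $e^{-l\varepsilon/2}|y|$ for odd $l$. Summing the geometric series over $l\geq1$, we find for $|z|\leq\varepsilon^{-1/8}$ that
\begin{align*}
 -\log\Phi(wz)&=|z|^2-\varepsilon x^2+\frac\varepsilon{24}(x^4+y^4)+O\bigl(\varepsilon^2(1+|z|)^6\bigr),\\
 1-\phi(\sqrt\varepsilon x)&=2\varepsilon x^2-\frac{11}6\varepsilon^2x^4+O(\varepsilon^3x^6).
\end{align*}
Hence, in the same range,
\[
 \frac{\Psi(z)}\varepsilon=e^{-|z|^2}\Bigl(2x^2+\frac\varepsilon6x^4-\frac\varepsilon{12}x^2(x^4+y^4)+O\bigl(\varepsilon^2|z|^2(1+|z|)^8\bigr)\Bigr).
\]
By \eqref{eq:tail}, the region $|z|>\varepsilon^{-1/8}$ contributes $O(\varepsilon^2)$ to $c_\varepsilon$. If $P$ is a homogeneous polynomial of degree $2k\geq2$, then
\[
 \frac1\pi\int_\CC\frac z{\bar z}P(x,y)e^{-|z|^2}\frac{dA(z)}{|z|^2}=\frac{(k-1)!}{2\pi}\int_0^{2\pi}e^{2i\theta}P(\cos\theta,\sin\theta)\,d\theta.
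\]
For $P=x^2$, $x^4$, and $x^2(x^4+y^4)$ this equals $1/4$, $1/4$, and $7/16$, respectively. Thus
\[
 c_\varepsilon=\frac12+\varepsilon\Bigl(\frac1{24}-\frac7{192}\Bigr)+O(\varepsilon^2)=\frac12+\frac\varepsilon{192}+O(\varepsilon^2),
\]
and $[m_B]_\RR\leq1/|c_\varepsilon|<2$ for small $\varepsilon$.
\end{proof}

Together with Theorem~\ref{thm:general}, these estimates prove all assertions of Theorem~\ref{thm:B}.

\section{Comparison of the real and complex UMD constants}\label{sec:RC}

\begin{proof}[Proof of Theorem~\ref{thm:RC}]
The identity
\[
 \zeta=\frac14\int_0^{2\pi}e^{i\theta}\,|\zeta|\sgn\re(e^{-i\theta}\zeta)\,d\theta
\]
writes every $\CC$-transform as an integral of $\RR$-transforms with total weight $\pi/2$. Hence $\beta^\CC_{p,X}\leq\frac\pi2\beta^\RR_{p,X}$.

For the converse let $r\geq2$ and $\Sigma=\{-1,1\}^r$. Let $\chi_k$ be the $k$th coordinate and $a_k=e^{-2\pi ik/r}/r$. By \eqref{eq:gammar}, the hypothesis \eqref{eq:hyp} holds with $\KK=\RR$ and $\gamma=\gamma_r$. So the spaces from Proposition~\ref{prop:main} satisfy $\limsup\beta^\RR_{p,X_N}/N\leq\gamma_r$.

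On $\Sigma^N=\{-1,1\}^{rN}$ consider the function $f(z)=\delta_z$ and the dyadic $\CC$-transform $M$ with $\zeta_n=e^{2\pi in/r}$. For $v\in\Sigma^{j-1}$ the function $J_{v,k}f(z)=\ind{\{z\succeq v\}}\chi_k(z_j)$ lies in the range of $\Delta_{(j-1)r+k}$, so $M$ multiplies it by $e^{2\pi ik/r}$. It follows that $\EE K_j(Mf,f)=1$ for every $j$. By \eqref{eq:sandwich},
\[
 \beta^\CC_{p,X_N}\geq\EE\|Mf\|_{X_N}\geq\EE K(Mf,f)=N.
\]
Thus the supremum in question is at least $1/\gamma_r$, which tends to $\pi/2$.
\end{proof}

\end{document}
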